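\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand\themainthm{\Roman{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}\newcommand{\BB}{\mathbb B}
\newcommand{\cO}{\mathcal O}\newcommand{\cF}{\mathcal F}\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\bQ}{\mathbf Q}\newcommand{\br}{\mathbf r}\newcommand{\bx}{\mathbf x}
\newcommand{\be}{\mathbf e}\newcommand{\fq}{\mathfrak q}
\newcommand{\RHom}{R\mathrm{Hom}}

\title[Zamolodchikov's recursion and blowup equations]
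{Zamolodchikov's recursion and the refined blowup equations for Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove refined blowup equations for the motivic Donaldson--Thomas theory of a Calabi--Yau threefold, with flux along a contractible configuration of smooth ruled surfaces. No torus action is needed, and the threefold may be compact or elliptically fibred. For local threefolds we obtain unity and vanishing equations of the form conjectured by Huang, Sun and Wang, together with a recursion for all refined invariants. We show by wall-crossing that Zamolodchikov's residue recursion holds along a ruled surface in any Calabi--Yau threefold, and then that its solutions are closed under the blowup product.
\end{abstract}

\maketitle
\setcounter{section}{-1}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

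Blowup equations are bilinear identities among copies of a partition function evaluated at different values of two equivariant parameters. Nakajima and Yoshioka proved them for instanton partition functions~\cite{NY}. Building on~\cite{GG,GHKK}, Huang, Sun and Wang~\cite{HSW} conjectured that they hold for the refined topological string on every local Calabi--Yau threefold. The conjecture is now a standard way to compute refined invariants of non-toric and elliptic threefolds~\cite{GHKSW,KKKL}.

The known proofs depend on special geometry. Fu, Guo and Zhang~\cite{FGZ} used an anticanonical elliptic curve to prove the Nekrasov--Shatashvili limit of one vanishing equation, in the Gromov--Witten theory of local weak del Pezzo surfaces. Zhao~\cite{Zhao} proved the fully refined equations for $K$-theoretic stable pairs on local $\mathbb F_0,\mathbb F_1,\mathbb F_2$, by reducing them to the instanton case through the toric vertex.

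We prove fully refined equations by an argument that examines one divisor at a time and is insensitive to the rest of the threefold.

\subsection{The refined partition function}
Let $X$ be a smooth quasi-projective complex threefold with a nowhere vanishing $3$-form, and let $H$ be an ample class. A \emph{ruled surface} is a smooth projective surface with a morphism onto a curve whose general fibre is $\PP^1$. Singular fibres are arbitrary. Thus every surface of negative Kodaira dimension except $\PP^2$ is ruled.

Fix finitely many ruled surfaces $D_i\subset X$, over curves of genus $g_i$. Refined invariants depend on an orientation, which exists if $X$ is projective or has a spin projective compactification~\cite{JU}. Throughout, we fix an orientation that is \emph{admissible} for the $D_i$ (\S\ref{ss:adm}). For rational $D_i$ every orientation is admissible. For $g_i>0$ this is a hypothesis, which excludes twists by local systems on the base curve.

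The refined Donaldson--Thomas partition function is
\[
Z_X=\sum_\beta Z_{X,\beta}\,\bQ^\beta=\sum_{\beta,n}[\operatorname{Hilb}(X,\beta,n)]\,q^n\bQ^\beta ,
\qquad \beta\in H_2(X,\Z)/\text{torsion}.
\]
The bracket is the Hodge--Deligne polynomial, in variables $u,v$, of the vanishing cycle cohomology. Let $y$ be the class of $\mathbb L^{1/2}$, and put
\[
q_1=qy,\qquad q_2=y/q,\qquad \kappa=q_1q_2=y^2=uv .
\]
Let $\K_0$ be an algebraic closure of $\Q(u,v)$ and $\K$ one of $\K_0((q))$. Fix compatible roots of $u,q,y$.

\subsection{The blowup sum}
Choose automorphisms $\sigma_1,\sigma_2$ of $\K$ that fix the roots of $u$ and act on the roots of $q_1,q_2$ by
\[
\sigma_1(q_1,q_2)=(q_1,q_2/q_1),\qquad \sigma_2(q_1,q_2)=(q_1/q_2,q_2).
\]
On rational functions these are the usual substitutions. Our results hold for every choice.

An \emph{$\br$-field} is a class $\br\in H^2(X,\Z)$ with $\br|_{D_i}\equiv K_{D_i}\bmod 2$ for all $i$. Put
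\[
\chi_i(\br)=\chi\big(D_i,\cO(\tfrac12(\br+D_i))\big),\qquad
\epsilon_i=(-1)^{1-g_i}u^{g_i}\kappa^{D_i^3/24}.
\]
For $N=\sum n_iD_i$ with $n_i\in\Z$, let
\[
\mathsf m(N)=\bQ^{-N(N+\br)/2}\,\kappa^{-(4N^3+6N^2\br+3N\br^2)/24}\prod_i\epsilon_i^{n_i}.
\]
This is the contribution of the perturbative free energy, up to a factor independent of $N$. The \emph{blowup sum} of a series $Z$ is
\begin{equation}\label{eq:B}
\cB_\br(Z)=\sum_N\mathsf m(N)\,(\sigma_1Z)\big(\bQ q_1^{N+\br/2}\big)\,(\sigma_2Z)\big(\bQ q_2^{N+\br/2}\big),
\end{equation}
where $\bQ q_j^R$ denotes the substitution $\bQ^\beta\mapsto q_j^{R\cdot\beta}\bQ^\beta$. The sum converges $H$-adically under the condition
\begin{equation}\label{eq:P}
H\cdot N^2<0\quad\text{for all nonzero real combinations $N$ of the $D_i$}.
\end{equation}
This holds if a projective morphism with image of dimension at least two contracts the $D_i$ to points, by the negativity of exceptional curves on a general hyperplane section.

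\subsection{Main results}
The first result gives linear equations for $Z_X$.

\begin{mainthm}\label{thm:I}
For every ruled surface $D$ there are series
\[
W^D_\nu=1+\sum_{\substack{\gamma\ \mathrm{effective\ on}\ D\\ \nu+K_D\cdot\gamma<0}}W_{\nu,\gamma}\,\bQ^\gamma,
\qquad W_{\nu,\gamma}\in\Q(u,q_1^{1/2},q_2^{1/2}),\quad\nu\ge0,
\]
such that for every Calabi--Yau threefold $X\supset D$, compact or not, with an admissible orientation,
\begin{equation}\label{eq:I}
Z_X=\sum_{D\cdot\beta\ge0}Z_{X,\beta}\,\bQ^\beta\,W^D_{D\cdot\beta}.
\end{equation}
The $W^D_\nu$ are the unique solutions of this shape of Zamolodchikov's recursion, in the form of Definitions~\ref{def:V} and~\ref{def:V2}.
\end{mainthm}

The blowup sum satisfies the same equations, with a shift.

\begin{mainthm}\label{thm:II}
Assume~\eqref{eq:P}. Let $Z$ satisfy~\eqref{eq:I} for every $D_i$; for example, let $Z=Z_X$. For any $\br$-field write $\cB_\br(Z)=\sum B_\beta\bQ^\beta$. Then, for every $i$,
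\[
\cB_\br(Z)=\sum_{D_i\cdot\beta\ge\chi_i(\br)}B_\beta\,\bQ^\beta\,W^{D_i}_{D_i\cdot\beta-\chi_i(\br)} .
\]
\end{mainthm}

For local threefolds these equations close up. Call $\beta$ \emph{neutral} if $D_i\cdot\beta=0$ for all $i$. Neutral monomials are the mass parameters of~\cite{HSW}. Let $\widehat Z_X$ be $Z_X$ divided by the sum of its neutral terms.

\begin{mainthm}\label{thm:III}
Assume~\eqref{eq:P}. Assume also that $J=-\sum\lambda_iD_i$ is nonnegative on all proper curves of $X$, for some $\lambda_i>0$. Put $h(\br)=\sum\lambda_i\chi_i(\br)$.
\begin{enumerate}
\item[(a)] The coefficients of $\widehat Z_X$ lie in $\Q(u,q_1^{1/2},q_2^{1/2})$. They are determined recursively by the $W_\nu^{D_i}$, the maps $H_2(D_i)\to H_2(X)$ and the classes of the $D_i$.
\item[(b)] If $h(\br+2N)\ge0$ for all $N$, then
\[
\cB_\br(\widehat Z_X)=\Lambda\,\widehat Z_X ,
\]
where $\Lambda$ is a monomial times a series in the mass parameters. If $J$ is positive on all non-neutral effective classes, then $\Lambda=\sum_{h(\br+2N)=0}\mathsf m(N)$.
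\item[(c)] If $h(\br+2N)>0$ for all $N$, then $\cB_\br(\widehat Z_X)=0$.
\end{enumerate}
\end{mainthm}

Parts (b) and (c) are the unity and vanishing equations. The ``monomial'' in (b) only compensates for the factor omitted from $\mathsf m(N)$. The theorem applies in any rank and to elliptic threefolds with any gauge algebra, provided that the compact divisors are smooth and ruled. We do not treat singular divisors, and we treat $\PP^2$ only when $X=K_{\PP^2}$. We also do not compare the motivic refinement with the $K$-theoretic or Gromov--Witten ones.

The residue recursion is due to Zamolodchikov~\cite{Zam} for conformal blocks; see~\cite{Yan,SB} for instanton partition functions. Toda~\cite{Toda} found wall-crossing constraints on stable pairs of threefolds containing $\PP^2$. Buelles and Moreira~\cite{BM} obtained rationality and Weyl symmetry for numerical invariants along a ruled divisor. What we need, and add, is the refined statement with the exact poles and residues. The $W_\nu^D$ play the role of Wilson loops. Expansions of compact threefolds in Wilson loops were proposed in~\cite{HKKW}, and blowup equations with Wilson loops in~\cite{KKK}. Our intermediate moduli spaces are modelled on those of~\cite{NY2}, and our treatment of flops follows~\cite{Cal}. Reading residue conditions from an action on polynomials is an idea of~\cite{GKV}.

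\subsection{Outline of the paper}
In \S\ref{s:setup} we set up the wall-crossing formula. In \S\ref{s:curve} we solve it for a wall governed by the vector bundles on a curve. In \S\ref{s:rec} we prove Theorem~\ref{thm:I}, and in \S\ref{s:blow} Theorems~\ref{thm:II} and~\ref{thm:III}. Local, elliptic and compact examples are given in \S\ref{s:ex}.

\section{Refined invariants and wall-crossing}\label{s:setup}

\subsection{The integration map}
Fix a smooth projective compactification $\overline X$. We use two derived stacks of perfect complexes on $\overline X$. The first parametrizes rank zero complexes supported in $X$. The second parametrizes rank one complexes that are invertible near $\overline X\setminus X$ and have a fixed determinant $\cO(N)$, with $N=\sum n_iD_i$.

Both are $(-1)$-shifted symplectic. For projective $X$ this is~\cite[Theorem~2.5 and \S3.2]{PTVV}. The same transgression works in general. Indeed, outside a closed subset that is proper over the stack, the universal complex is canonically $0$ or $\cO(N)$. The pulled-back form is therefore supported on that subset and can be integrated against the volume form. Nondegeneracy is Serre duality for the complex of endomorphisms, taken traceless in rank one.

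An \emph{orientation} is a square root $o$ of the virtual canonical bundle with
\[
o(E\oplus E')\cong o(E)\otimes o(E')\otimes\det\RHom(E,E'),
\]
compatibly with squares. It defines a vanishing cycle sheaf $\varphi$~\cite{BBBJ,Des}. For a bounded constructible set $\mathcal S$ of sheaves, let $[\mathcal S]\in\K_0$ be the Hodge--Deligne series of $H_c^*(\mathcal S,\varphi)$. Monodromy is recorded by fractional powers of $u/v$, so that the bracket is multiplicative. On a smooth open substack of dimension $d$, oriented by its canonical bundle, the bracket is $y^{-d}$ times the usual series.

Let $I(\mathcal S)=\sum_\alpha[\mathcal S_\alpha]x^\alpha$, where $\alpha$ runs over classes and $x^\alpha x^{\alpha'}=y^{\chi(\alpha,\alpha')}x^{\alpha+\alpha'}$. The integral identity~\cite[Theorem~1.2]{Des} says that pulling $\varphi$ back to filtered objects and pushing it to graded objects gives $\varphi$, twisted by $\mathbb L^{\chi/2}$. We use it in the following form. Suppose that $\mathcal S$ consists of all extensions $0\to E'\to E\to E''\to0$ with $E'\in\mathcal S'$ and $E''\in\mathcal S''$, and that the subobject is unique. Then
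\begin{equation}\label{eq:int}
I(\mathcal S)=I(\mathcal S')\,I(\mathcal S''),
\end{equation}
provided that $\mathcal S$ is bounded in each class. Our rank zero objects have determinant $\cO(nD)$ for a ruled surface $D$. Since $nD$ does not move, fixing the determinant of a sum or of its rank one summand gives the same d-critical stack.

\subsection{Flops and admissible orientations}\label{ss:adm}
Let $\iota:D\hookrightarrow X$ be ruled over a curve $C$ of genus $g$. Write $f$ for the fibre class and $K=K_D=D|_D$. A $(-1)$-curve $e\subset D$ has normal bundle $\cO(-1)^2$ in $X$. Its flop $X^+$ is a smooth algebraic space, in which $D$ becomes its blowdown $D^+$. The derived equivalence of~\cite{VdB} transports the stacks, the symplectic forms and the orientation to $X^+$. In the study of a single surface we allow $X$ to be any such model. We fix a sequence of flops in the fibres of $D$ that ends with a $\PP^1$-bundle.

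Suppose that $D$ is a $\PP^1$-bundle. For a family $G$ of complexes on $D$, the triangle
\[
\RHom_D(G,G)\to\RHom_X(\iota_*G,\iota_*G)\to\RHom_D(G,G)^\vee[-3]
\]
trivializes the square of $o_D(G)=o(\iota_*G)\otimes\det\RHom_D(G,G)^{-1}$. We call $o$ \emph{admissible} if the resulting $\Z/2$-torsor is always trivial. For a general ruled surface we require this after the chosen flops.

\begin{lemma}\label{lem:or}
Let $D$ be a $\PP^1$-bundle.
\begin{enumerate}
\item[(a)] If $g=0$, every orientation is admissible.
\item[(b)] If $\overline X$ retracts onto $D$, any orientation has an admissible twist.
\item[(c)] An admissible orientation is invariant under $\otimes\,\cO(D)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The torsor $o_D$ is additive in exact triangles. If $g=0$, then $D$ has a full exceptional collection. Every family is then an iterated extension of shifts of families $\mathcal V\otimes G_0$, with $G_0$ fixed and $\mathcal V$ a vector bundle on the base. These are pulled back from the simply connected stacks $BGL_n$, which proves (a). For (b), twist $o$ by the pullback of $o_D$ under the derived pushforward along the retraction.

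For (c), put $G=L\iota^*E$. The triangle $E(-D)\to E\to\iota_*G$ and the identity $\RHom(E(-D),\iota_*G)=\RHom_D(G,G)^\vee[-2]$ give
\[
o(E)\otimes o(E(-D))^{-1}\cong o_D(G).
\]
By adjunction, the trivialization of the square of the left side depends only on $G$. So the two trivializations differ by an invertible function of $G$. Such a function takes the same value on an extension as on the direct sum, and every complex on $D$ is an iterated extension of shifted line bundles. As $\operatorname{Pic}^0(D)$ is proper, the function takes countably many values. It is therefore locally constant, and does not change the torsor.
\end{proof}

\subsection{Modifications along a divisor}
Let $\Sigma$ be a bounded constructible family of proper subschemes $\Gamma\subset X$ of dimension at most one, with no associated points on $D$ and with fixed $\nu=D\cdot\Gamma$. A \emph{$\Sigma$-sheaf} is a rank one sheaf $E$ with determinant $\cO(nD)$ that agrees off $D$ with $I_\Gamma$ for some $\Gamma\in\Sigma$. The difference $[I_\Gamma]-[E(-nD)]$ is a rank zero element of $K_0(D)$. Let $\gamma\in H_2(D,\Z)$ be its curve class and $\chi$ its Euler characteristic. We call $(n,\gamma,\chi)$ the class of $E$. Let
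\[
F_\Sigma=\sum[\text{torsion-free $\Sigma$-sheaves of class }(0,\gamma,\chi)]\,\bQ^\gamma q^\chi .
\]
Only effective $\gamma$ occur. Stratifying the Hilbert scheme by $\Gamma$ gives
\begin{equation}\label{eq:strat}
Z_X=\sum_\Sigma\bQ^{[\Gamma]}q^{\chi(\cO_\Gamma)}\,\iota_*F_\Sigma ,
\end{equation}
with one family $\Sigma$ for each value of $([\Gamma],\chi(\cO_\Gamma))$.

Let $(\cT,\cF)$ be a torsion pair in $\operatorname{Coh}(X)$ with $\cF$ supported on $D$. Let $\cM(\cF)$ consist of the $\Sigma$-sheaves in $\cT$ whose torsion subsheaf lies in $\cF$. If $\cF\subset\cF'$, then
\begin{equation}\label{eq:wc}
I(\cT\cap\cF')\,I(\cM(\cF))=I(\cM(\cF'))\,I(\cT\cap\cF').
\end{equation}
Indeed, both sides count the $E\in\cT$ with torsion in $\cF'$. On the left the subobject is the $\cT$-part of the torsion of $E$, and on the right it is the $\cT'$-part of $E$. If one side is bounded in each class, so is the other, and the same classes occur.

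\section{Wall-crossing along a curve}\label{s:curve}

\subsection{Regular pairs}
Put
\[
\xi(x)=\frac{\big(x+x^{-1}-(u+v)/y\big)^g}{x+x^{-1}-y-y^{-1}},\qquad
\zeta(x)=x^{g-1}\xi(x)=\sum_{d\ge0}[\operatorname{Sym}^dC]\,x^d .
\]
Consider the quantum torus over $\K_0$ with
\[
\bx_{k,l}\,\bx_{k',l'}=y^{(kl'-k'l)/2}\,\bx_{k+k',l+l'}.
\]
For $P=\sum P_{k,l}\bx_{k,l}$ write $P_k(t)=\sum_lP_{k,l}t^l$. A sheaf on $C$ of rank $r$ and degree $d$ is given the class $(2r,2d)$. Let $\BB_>$ and $\BB_\le$ be the generating series of vector bundles whose Harder--Narasimhan slopes are all positive, respectively all nonpositive.

Extend the total degree in $u,v$ to $\K_0$, and complete so that elements of very negative degree are small. Then the product
\[
\BB=\BB_>\BB_\le=1+\sum_{r\ge1,\,d\in\Z}b_r\,\bx_{2r,2d}
\]
converges. Siegel's formula~\cite{BD} says that $b_r$ is independent of $d$, and that
\begin{equation}\label{eq:siegel}
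b_1=\frac{(y+y^{-1}-(u+v)/y)^g}{y-y^{-1}},\qquad b_r=\xi(y^{2r-1})\,b_{r-1}\quad(r\ge2).
\end{equation}

\begin{definition}
Let $P^-,P^+$ be supported in the same coset of $2\Z^2$. Suppose that $P^-_k\in\K_0((t^{-1}))$ vanishes for almost all $k$, and that $P^+_k\in\K_0((t))$ vanishes for $k\ll0$. The pair is \emph{regular} if
\[
\BB_\le P^-\BB_\le^{-1}=\BB_>^{-1}P^+\BB_> .
\]
\end{definition}
The coefficients $P^0_k$ of this common value $P^0$ are Laurent polynomials. Products of regular pairs are regular.

\subsection{Poles and residues}
\begin{proposition}\label{prop:curve}
For a regular pair, $P^\pm_k$ are the two expansions of one rational function $P_k$, and $P_0(t)=P_0(t^{-1})$. For $k\ge0$, the poles of $P_{-k}$ in $\K_0^*$ are simple and lie at $t^2=y^{\pm k'}$, where $k'=k+2b$ and $b\ge1$. Moreover,
\begin{equation}\label{eq:res}
P_{-k}\big((y^{k'}e^s)^{\pm1/2}\big)-P_{-k'}(y^{\pm k/2})\prod_{i=0}^{b-1}\xi(y^{2i+1}e^s)
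\end{equation}
is regular at $s=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: rationality.} Let $\tau$ be the automorphism that multiplies $P_k$ by $t^k$. It corresponds to tensoring with a line bundle of degree one. The series $\BB_{(0,1]}$ of bundles with slopes in $(0,1]$ has Laurent polynomial coefficients, and
\[
\BB_>=\tau(\BB_>)\,\BB_{(0,1]},\qquad \tau(\BB_\le)=\BB_{(0,1]}\,\BB_\le .
\]
By induction on $k$, the coefficients of $\BB_>$ and $\BB_\le$ are rational in $t$. Their product \emph{as rational functions} is $\tau$-invariant, and so equals $1$. Hence $P^+=\BB_>P^0\BB_>^{-1}$ and $P^-=\BB_\le^{-1}P^0\BB_\le$ agree as rational functions.

\emph{Step 2: symmetry.} Now multiply as series. Consider the coefficient of $\bx_{k',l'}$ in $\BB_>P^0\BB_\le$. A term that uses $P^0_k$ and a bundle of degree $d$ from $\BB_>$ has degree at most $-d(k+k')+\text{const}$. So for $k'\gg0$ the product converges, and it equals both $\BB P^-$ and $P^+\BB$. Explicitly,
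\[
\sum_kb_{(k'-k)/2}\Big(y^{-kl'/2}P_k(y^{k'/2})-y^{kl'/2}P_k(y^{-k'/2})\Big)=0 .
\]
As $l'$ varies, this is equivalent to
\begin{equation}\label{eq:sym}
b_{(k'-k)/2}\,P_k(y^{k'/2})=b_{(k'+k)/2}\,P_{-k}(y^{-k'/2})\qquad\text{for all }k.
\end{equation}
This holds for infinitely many $k'$, and $b_r\ne0$. Hence $P_0$ is symmetric, and $P_{-k}=0$ implies $P_k=0$.

\emph{Step 3: basic pairs.} Define $M^l$ by $M^l_{-1}=t^l$ and $M^l_1=t^{-l}\xi(t^2)$, all other coefficients being zero. We claim that its expansions $M^\pm$ form a regular pair.

First, $\BB M^-=M^+\BB$. For $k'\ge3$ the sums converge and the identity is~\eqref{eq:sym}, which follows from~\eqref{eq:siegel}. For $k'=1$ it says that the expansions of $\xi(x)$ at $0$ and $\infty$ differ by $b_1\sum_{m\in\Z}(y^m-y^{-m})x^m$. This follows from partial fractions.

Now put $M'=\BB_\le M^-\BB_\le^{-1}$ and $M''=\BB_>^{-1}M^+\BB_>$. Suppose that $M'_k=M''_k$ for $k<k'$. In
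\[
\BB_>(M'\BB_\le)=\BB M^-=M^+\BB=(\BB_>M'')\BB_\le
\]
the terms with $k<k'$ cancel. Indeed, those involving two nonzero bundles have $k+k'\ge2k+4>0$, so they converge and can be regrouped. Thus $M'_{k'}=M''_{k'}$, and the claim follows by induction.

\emph{Step 4: generation.} The lowest nonzero $P_k$ equals $P^0_k$, so it is a Laurent polynomial. If $k<0$, we can remove it by subtracting products of $|k|$ elements $M^l$. After finitely many steps no negative $k$ occurs, and by Step 2 only a symmetric Laurent polynomial $P_0$ remains. So it suffices to prove the remaining assertions for products of the $M^l$. Their coefficients are even or odd, and have poles only in $\pm y^{\Z/2}$.

\emph{Step 5: residues.} Represent $P$ by the operator $\sum_kP_k(ty^{k/2})T^k$, where $T\phi(t)=\phi(ty)$. For a suitable constant $c$, the function
\[
\eta(t)=c\,t^{g-1}\frac{(1-ut^{-2})^g}{1-t^{-2}}
\qquad\text{satisfies}\qquad \eta(t^{-1})\eta(ty)=\xi(t^2y).
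\]
Apply the automorphism $T^{-1}\mapsto\eta(t)T^{-1}$. Then $M^l$ acts by
\[
\phi\longmapsto y^{-l/2}\big(t^l\eta(t)\phi(t/y)+t^{-l}\eta(t^{-1})\phi(ty)\big).
\]
This preserves symmetric Laurent polynomials, because a symmetric function cannot have a simple pole at $t=\pm1$. So the image $\sum C_kT^k$ of $P$ preserves them too. For $k\ge0$,
\[
C_{-k}(t)=P_{-k}(ty^{-k/2})\prod_{i=0}^{k-1}\eta(ty^{-i}).
\]
At $t=y^{(k+m)/2}$, the terms $C_{-k}$ and $C_{-m}$ evaluate $\phi$ at mutually inverse points. The jet of $\phi$ there is independent of its jets at the points used by the other terms. Hence $C_{-k}$ is regular if $m=k$ or $m\not\equiv k\bmod2$. Otherwise $C_{-k}$ and $C_{-m}$ have at most simple poles, with opposite residues.

On $y^{\Z/2}$ the function $\eta$ has no zero, and its only pole is a simple pole at $1$. For $-k\le m<k$ with $m\equiv k$, the product of the $\eta$'s already has a pole, so $P_{-k}$ is regular at $y^{m/2}$. This locates the poles. For $m=k+2b$ and $t=y^{k+b}e^{s/2}$, the additional factors in $C_{-m}$ are
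\[
\prod_{i=0}^{b-1}\eta(y^{-i}e^{s/2})\,\eta(y^{i+1}e^{s/2}).
\]
Their residue at $s=0$ is that of $-\prod_i\xi(y^{2i+1}e^s)$. This gives~\eqref{eq:res} with the upper sign. Inverting $u,v,y$ is an anti-automorphism of the quantum torus that fixes each $M^l$, and it gives the lower sign.
\end{proof}

\section{Zamolodchikov's recursion}\label{s:rec}

\subsection{The recursion for a $\PP^1$-bundle}
In exponents of $q_1^iq_2^j$ in this section, $i$ and $j$ run over $\Z+\frac12$. Let $\Pi=\{q_1^iq_2^j:i>0>j\}$. For the fibre class and for a $(-1)$-curve $e$, put
\[
Z_{\pm f}=\prod_{p\in\Pi}\zeta(p\,\bQ^{\pm f}),\qquad Z_{\pm e}=\prod_{p\in\Pi}(1+p\,\bQ^{\pm e}).
\]
Call $\gamma\cdot f$ the \emph{horizontal degree} of $\gamma\in H_2(D,\Z)$. Let $\cR_D$ be the ring of series $\sum F_\gamma\bQ^\gamma$ over $\K$ with the following support condition. The horizontal degree is bounded below, and in each horizontal degree the support lies in finitely many translates of the monoid generated by the fibre components. This ring contains all series in effective classes.

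Let $D$ be a $\PP^1$-bundle. Put $w=z^2=\bQ^f$ and $\fq=\bQ^{-K/2-2(1-g)f}$, so that
\[
\bQ^\gamma=\fq^{\gamma\cdot f}z^{-K\cdot\gamma}.
\]
Write $z_{a,b}=q_1^{a/2}q_2^{b/2}$.

\begin{definition}\label{def:V}
For $\nu\in\Z$, let $V_\nu(D)$ be the space of $F\in\cR_D$ such that $F^\circ=z^{-\nu}F/Z_f$ has the following properties.
\begin{enumerate}
\item[(Z1)] The coefficient of each power of $\fq$ is a rational function of $z$, invariant under $z\mapsto z^{-1}$. Its poles in $\K^*$ are simple and lie at $w=(q_1^aq_2^b)^{\pm1}$, with integers $a,b\ge1$.
\item[(Z2)] For $a,b\ge1$, the following difference is regular at $s=0$:
\[
F^\circ(z_{a,b}e^{s/2})-\fq^{ab}\,F^\circ(z_{a,-b})\prod_{0<i<a,\ |j|<b}\xi(e^sq_1^iq_2^j).
\]
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:bundle}
If $D$ is a $\PP^1$-bundle, then $F_\Sigma\in V_\nu(D)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the walls.} Let $\pi:X\to Y$ contract $D$ to $C$~\cite{Art}. A line bundle $\cO(1)$ of fibre degree one extends to the formal neighbourhood of $D$, because $H^2(D,-nK)=0$ for $n\ge1$. All twists below are taken there. For $\ell\in\Z$ we have a torsion pair~\cite[\S3]{VdB}
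\[
\cT_\ell=\{E:R^1\pi_*E(-\ell-1)=0\},\qquad \cF_\ell=\{E:\pi_*E(-\ell)=0\}.
\]
Put $\cM_\ell=\cM(\cF_\ell)$ and $\cK_\ell=\cT_{\ell-1}\cap\cF_\ell$.

If $E\in\cK_\ell$, then $E(D)\in\cF_{\ell-2}$, so the natural map $E\to E(D)$ vanishes. Thus $E$ is a sheaf on $D$ with $R\pi_*E(-\ell)=0$. It follows that $\Phi_\ell(G)=\iota_*(\pi^*G(\ell-1))$ is an equivalence $\operatorname{Coh}(C)\to\cK_\ell$. It identifies the smooth stack of sheaves on $C$ with an open substack. By admissibility, this substack is oriented by its canonical bundle. We have
\[
\chi(\Phi_\ell G,\Phi_\ell G')=2(rd'-r'd),
\]
in agreement with \S\ref{s:curve}.

For a $\Sigma$-sheaf $E$ of class $(n,\gamma,\chi)$ put
\[
k=\ell+2n,\qquad m=\gamma\cdot f,\qquad \mu=\nu+K\cdot\gamma .
\]
Numerically, $\cO(\ell-1)=\frac{1-\ell}2K-\lambda f$ for some $\lambda\in\Q$. Riemann--Roch gives
\[
\chi(E,\Phi_\ell G)=kd-rl,\qquad\text{where}\quad l=\mu-(1-g)k^2+\lambda k .
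\]
After multiplication by $e^{\ell D/2}$, the Chern characters of objects of $\cK_\ell$ lie in the span of $D+D^3/24$ and $f$. Expanding $e^{\ell D/2}\operatorname{ch}E$, we find that the cosets of $K(\cK_\ell)$ are the level sets of
\begin{equation}\label{eq:inv}
m+\frac{k^2}4\qquad\text{and}\qquad \chi+\frac{k\mu}2-(1-g)\frac{k^3-k}6 .
\end{equation}

\emph{Step 2: boundedness.} By~\cite{VdB}, a sheaf $E\in\cM_\ell$ is determined by the module $\pi_*E(-\ell)\oplus\pi_*E(-\ell-1)$ over $\pi_*\mathcal End(\cO\oplus\cO(1))$. This module is torsion-free. So it is a submodule of the largest torsion-free extension of its restriction to $Y\setminus C$, which is coherent and depends only on $\Gamma$. The quotient has two summands, supported on $C$. Their generic lengths $r,r'\ge0$ and Euler characteristics $d,d'$ are affine coordinates on the set of classes.

Modulo its zero-dimensional part, the quotient is killed by the $(r+r')$-th power of the ideal of $C$. So for fixed $r,r'$ the numbers $d,d'$ are bounded below, and for fixed $r,r',d,d'$ the family is bounded. Let
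\[
F_k=\sum[\cM_k(0,\gamma,\chi)]\,z^{-\nu}\bQ^\gamma q^\chi,\qquad F_{-\infty}=z^{-\nu}F_\Sigma ,
\]
and write $F_k[m]$ for the coefficient of $\fq^m$. The bounds on $d,d'$ say that
\[
F_k[m]\in\cA_k:=\K_0[[wq^{k+1},w^{-1}q^{-k}]][z^{\pm1},q^{\pm1}].
\]
By Lemma~\ref{lem:or}(c), the part of $\cM_\ell$ with determinant $\cO(nD)$ has generating series $F_{\ell+2n}$.

On a coset of $K(\cK_\ell)$, the number $k$ is bounded below on $\cM_\ell$, because $r'\ge0$. It is bounded above on $\cM_{\ell-1}$, because there $r\ge0$. It is also bounded below on $\cM_{\ell-1}$, since each of its sheaves has a subsheaf in $\cM_\ell$ with quotient in $\cK_\ell$.

\emph{Step 3: one wall.} Let $\cF'$ be generated under extensions by $\cF_{\ell-1}$ and the $\Phi_\ell(G)$ with $G$ a bundle with nonpositive slopes. It is the torsion-free part of a torsion pair. Apply~\eqref{eq:wc} to $\cF_{\ell-1}\subset\cF'\subset\cF_\ell$. Step 2 gives the required boundedness, and we obtain
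\[
\BB_\le\,I(\cM_{\ell-1})\,\BB_\le^{-1}=I(\cM(\cF'))=(\mathbb A\BB_>)^{-1}I(\cM_\ell)\,\mathbb A\BB_> .
\]
Here $\mathbb A=\mathbb A(t^2)$ counts torsion sheaves on $C$, and $\mathbb A(xy)/\mathbb A(x/y)=\zeta(x)$. Conjugation by $\mathbb A$ multiplies the $k$-th coefficient by $c_k=\mathbb A(t^2y^{-k})/\mathbb A(t^2y^k)$.

Substitute $z=t^{-1}q^{-k/2}$ and put
\begin{equation}\label{eq:bP}
(\mathbf P^-_k,\mathbf P^+_k)=\fq^{k^2/4}\,q^{-(1-g)(k^3-k)/6}\,t^{-(1-g)k^2}\,(F_{k-1},\,F_k/c_k),\qquad k\equiv\ell\bmod 2.
\end{equation}
The exponents of $\fq$ and $q$ are the invariants~\eqref{eq:inv}. So the coefficient of each monomial in $\fq,q$ is a regular pair, up to the factors $t^{\lambda k}$. These factors do not affect the conclusions of Proposition~\ref{prop:curve}, which therefore hold for $\mathbf P$. For $k\le0$, the series $c_k$ is the product of the $\zeta(p/w)$ over $p=q_1^iq_2^j\in\Pi$ with $i-j=-k$.

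\emph{Step 4: the first walls.} Let $k\le\min(0,-m)$. Apply~\eqref{eq:wc} to $0\subset\cF_k$, for $n=0$ and horizontal degree $m$. Objects of $\cF_k$ are uniquely filtered by objects of the $\cK_\ell$ with $\ell\le k$. By~\eqref{eq:inv}, removing a two-dimensional object of $\cF_k$ lowers the horizontal degree by more than $|k|$. A torsion-free sheaf has nonnegative horizontal degree. So only objects supported on fibres occur, on either side. Their classes lie in the cone of $\cA_k$, so the right side is bounded in each class. Hence
\begin{equation}\label{eq:start}
F_{-\infty}[m]\in\cA_k,\qquad F_k[m]=F_{-\infty}[m]\prod_{\ell\le k}c_\ell .
\end{equation}
In particular, $F_k[m]=0$ for $m<0$ and $k\le0$.

\emph{Step 5: proof of \textup{(Z1)}.} Put
\[
\Delta_m=\prod_{a,b\ge1,\ ab\le m}\big(w+w^{-1}-q_1^aq_2^b-q_1^{-a}q_2^{-b}\big).
\]
Let $k\le0$. By~\eqref{eq:res} and Step 4, a coefficient of $F_{k-1}[m]$ can have a pole at $t^2=y^{\pm k'}$ only if $(k'^2-k^2)/4\le m$. All these poles are cancelled by $\Delta_m$. Thus $\Delta_mF_{k-1}[m]=\Delta_mF_k[m]/c_k$ as series, and this series lies in $\cA_{k-1}\cap\cA_k$. The product $\prod_{\ell<k}c_\ell$ is a unit of both rings. By induction on $k$, statement~\eqref{eq:start} holds for all $k\le0$ after multiplication by $\Delta_m$. In particular,
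\[
\Delta_mF^\circ_\Sigma[m]=\frac{\Delta_mF_{-1}[m]}{Z_fZ_{-f}} .
\]
Since $\mathbf P_0$ is symmetric, the right side is invariant under $z\mapsto z^{-1}$. The powers of $z$ on the left are bounded below. So both sides are symmetric Laurent polynomials in $z$, which proves (Z1).

\emph{Step 6: proof of \textup{(Z2)}.} For $k\ge0$ and $z=q^{k/2}/t$ we now have
\[
\mathbf P_{-k}=\fq^{k^2/4}\big(q^{(k^3-k)/6}t^{-k^2}\big)^{1-g}\,F_\Sigma^\circ(z)\prod_{p\in\Pi}\zeta(pw)\prod_{p\in\Pi,\ i-j>k}\zeta(p/w).
\]
Let $a\ge b\ge1$, $k=a-b$ and $k'=a+b$. Use~\eqref{eq:res} with the lower sign. The two points of evaluation are $z=z_{a,b}$ and $z=z_{a,-b}$. The arguments $q_1^iq_2^j$ of $\zeta$ range there over
\begin{align*}
&\{i>a,\ j<b\}\sqcup\{i>-a,\ j<-b,\ i>j\}&&\text{at }z_{a,b},\\
&\{i>a,\ j<-b\}\sqcup\{i>-a,\ j<b,\ i>j\}&&\text{at }z_{a,-b}.
\end{align*}
The second multiset exceeds the first by $S=\{|i|<a,\ |j|<b,\ i>j\}$. Summing exponents gives
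\[
\prod_Sq_1^iq_2^j=q^{a^2b+(b^3-b)/3}\,y^{b(a^2-b^2)}
=\frac{q^{(k'^3-k')/6}\,y^{kk'^2/2}}{q^{(k^3-k)/6}\,y^{k'k^2/2}} .
\]
So the monomial prefactors turn $\prod_S\zeta$ into $\fq^{ab}\prod_S\xi$. The product in~\eqref{eq:res} supplies the points $0<i=j<b$. Together with $S$, they contain one point from each pair $\pm(i,j)$ in the rectangle $|i|<a$, $|j|<b$, including the singular point $(\frac12,\frac12)$. As $\xi(x)=\xi(x^{-1})$, this is (Z2) for $(a,b)$. The upper sign gives the same computation with $y$ inverted. By (Z1), its result is (Z2) for $(b,a)$.
\end{proof}

\subsection{Singular fibres}
Let $D\to D^+$ contract the first curve $e$ of the chosen sequence, so that $H_2(D)=H_2(D^+)\oplus\Z e$.

\begin{definition}\label{def:V2}
Let $V_\nu(D)$ be the space of $F\in\cR_D$ with the following properties. The series $F/Z_e$ has finitely many terms over each class of $H_2(D^+)$. In the expansion
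\[
F^+:=Z_{-e}\cdot(F/Z_e)=\sum_k\bQ^{-ke}F^{(k)},\qquad F^{(k)}\in\cR_{D^+},
\]
we have $F^{(k)}\in V_{\nu+k}(D^+)$ for all $k$.
\end{definition}

\begin{lemma}\label{lem:flop}
The series $F_\Sigma/Z_e$ has finitely many terms over each class of $H_2(D^+)$. Each $F_\Sigma^{(k)}$ is a $q$-adically convergent sum of series $q^nF_{\Sigma^+}$, for families $\Sigma^+$ on $X^+$ with intersection number $\nu+k$.
\end{lemma}
\begin{proof}
Let $X\xrightarrow{\pi}Y\leftarrow X^+$ be the flop, with new curve $e^+$ of class $-e$. Let $\cF$ be generated by the $\cO_e(\ell-1)$ with $\ell\le0$, and let $\cF^+$ be generated by the $\cO_{e^+}(\ell-1)$ with $\ell<0$. Consider sheaves with trivial determinant that agree with some $I_\Gamma$ on $X\setminus D$. By~\cite{VdB}, both $\cM(\cF)$ and $\cM(\cF^+)$ correspond to the torsion-free modules over $\pi_*\mathcal End(\cO\oplus\cO(-D))$. So the derived equivalence identifies them.

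As in Step 2 above, $\chi$ and $\chi+K\cdot\gamma$ are bounded below over each class of $H_2(D^+)$, and each class is bounded. So we may compute with power series in $q\bQ^e$ and $\bQ^{-e}$.

The sheaf $\cO_e(\ell-1)$ is spherical, and its Euler pairing with our rank one sheaves is $\ell$. The generating series of its direct sums satisfies $\mathbb A(xy)/\mathbb A(x/y)=1+x$. Therefore~\eqref{eq:wc}, applied on $X$ and on $X^+$, gives
\[
F_\Sigma\,Z_{-e}=\widetilde F\,Z_e ,
\]
where $\widetilde F$ counts the ideal sheaves on $X^+$. Over each class of $H_2(D^+)$, the powers of $\bQ^e$ are bounded below in $F_\Sigma/Z_e$ and above in $\widetilde F/Z_{-e}$. This proves the first claim, and shows that $F_\Sigma^+=\widetilde F$. The second claim follows by stratifying $\widetilde F$ as in~\eqref{eq:strat}, since the flop preserves intersection numbers with $D$.
\end{proof}

\subsection{The universal series}
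For given $\nu$, call $\gamma$ \emph{dominant} if $\nu+K\cdot\gamma\ge0$.

\begin{proposition}\label{prop:W}
Let $D$ be any ruled surface.
\begin{enumerate}
\item[(a)] We have $F_\Sigma\in V_\nu(D)$.
\item[(b)] For each $\nu\ge0$ there is a unique $W_\nu\in V_\nu(D)$ of the shape stated in Theorem~\ref{thm:I}.
\item[(c)] For $\nu\in\Z$, a series $F\in\cR_D$ lies in $V_\nu(D)$ if and only if
\[
F=\sum_{\gamma\ \mathrm{dominant}}F_\gamma\,\bQ^\gamma W_{\nu+K\cdot\gamma}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
We use induction on the number of flops. Part (c) for $D^+$ shows that $V_\nu(D^+)$ is closed under coefficientwise convergent sums with a common support condition. So (a) follows from Proposition~\ref{prop:bundle} and Lemma~\ref{lem:flop}. We next make three observations.

First, every nonzero $F\in V_\nu(D)$ has a dominant term. For a $\PP^1$-bundle, the lowest coefficient of $F^\circ$ has no poles by (Z2). It is a symmetric Laurent polynomial, and its lowest term is a dominant term of $F$. In general, suppose that $F$ has no dominant term. Then neither has $F/Z_e$, since $K\cdot e=-1$. In its support choose $\gamma^+-ke$ with $\gamma^+$ minimal, first by horizontal degree and then by ample degree, and then with $k$ minimal. Then $\gamma^+$ is a minimal class in $F^{(k)}$. Part (c) for $D^+$ gives $\nu+k+K_{D^+}\cdot\gamma^+\ge0$, a contradiction.

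Second, for each $\nu\ge0$ there is $G_\nu\in V_\nu(D)$ with effective support and constant term $1$. Blow up $\nu$ general points of $D$, take the total space of the canonical bundle, and flop the $\nu$ exceptional curves. The result contains $D$ and a rigid curve $\Gamma$, the union of the flopped curves, with $D\cdot\Gamma=\nu$. The projective completion of a canonical bundle is spin, and its flops retract onto the blown-down surfaces. So there is an admissible orientation by Lemma~\ref{lem:or}(b). Take $F_{\{\Gamma\}}$ divided by its constant term, which is $1+O(q)$.

Third, $V_\nu(D)$ contains $\sum c_\gamma\bQ^\gamma G_{\nu+K\cdot\gamma}$ whenever $\sum c_\gamma\bQ^\gamma\in\cR_D$ has only dominant terms. Each summand belongs to it, because $\bQ^\gamma V_{\nu+K\cdot\gamma}=V_\nu$. For a $\PP^1$-bundle, only finitely many summands contribute to each power of $\fq$. In general, only finitely many contribute over each class of $H_2(D^+)$, and we use the closedness of the spaces for $D^+$.

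By the last two observations we can remove the nonconstant dominant terms of $G_\nu$ one at a time. This produces $W_\nu$, with coefficients in $\K_0((q))$. The first observation gives its uniqueness and (c). Finally, every automorphism of $\K$ over $\Q(u,q_1^{1/2},q_2^{1/2})$ preserves $V_\nu(D)$, and so fixes $W_\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:I}]
Let $V_\nu(D,X)$ be the $H$-adically closed span of the series $\bQ^\beta\,\iota_*W_{\nu+D\cdot\beta}$ with $\nu+D\cdot\beta\ge0$. In each of them, $\bQ^\beta$ is the only monomial satisfying this inequality. So equation~\eqref{eq:I} says exactly that $Z_X\in V_0(D,X)$. This follows from~\eqref{eq:strat} and Proposition~\ref{prop:W}, since~\eqref{eq:I} is a finite linear relation in each class.
\end{proof}

\section{The blowup equations}\label{s:blow}

\subsection{The blowup product on one surface}
Let $\rho\in K/2+H_2(D,\Z)$. Put $\chi(\rho)=\chi(D,\cO(\rho+K/2))$ and $\epsilon=(-1)^{1-g}u^g\kappa^{K^2/24}$. For $F\in V_\nu(D)$ and $G\in V_{\nu'}(D)$ define
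\begin{multline*}
F*_\rho G=\sum_{n\in\Z}\epsilon^n\,\bQ^{-n\rho-n^2K/2}\,\kappa^{-(3n\rho^2+3n^2\rho\cdot K+n^3K^2)/6}\,q_1^{n\nu}q_2^{n\nu'}\\
\times(\sigma_1F)(\bQ q_1^{\rho+nK})\,(\sigma_2G)(\bQ q_2^{\rho+nK}).
\end{multline*}
The sum converges in $\cR_D$, because the horizontal degree grows like $n^2$.

\begin{proposition}\label{prop:closure}
We have $F*_\rho G\in V_{\nu+\nu'-\chi(\rho)}(D)$.
\end{proposition}

We need some notation. A bar inverts $q_1,q_2,u$. Put
\[
\Omega=\frac1{(1-q_1)(1-q_2)},\quad
\Omega_m=q_1^m\sigma_1\Omega+q_2^m\sigma_2\Omega-\Omega,\quad
\theta_{a,b}=(q_1^a-1)(q_2^b-1)\Omega .
\]
For $m\ge0$ we have $\Omega_m=-\sum q_1^iq_2^j$, summed over integers $i,j\ge0$ with $i+j<m$. Also $\Omega_{-m}=\kappa^{-1}\overline{\Omega_{m-1}}$. So the virtual character $\Omega_m$ has rank $-m(m+1)/2$ and determinant $\kappa^{-(m^3-m)/6}$. From $\Omega_0=0$ we get
\begin{equation}\label{eq:char}
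q_1^aq_2^b\Omega_m+\theta_{a,b}-\sigma_1\theta_{c,b}-\sigma_2\theta_{a,c}
=\Omega_c+q_1^a\Omega_{-a}+q_2^b\Omega_{-b},\qquad c=a+b+m .
\end{equation}
Let $\operatorname{Exp}$ and $\be$ take sums of monomials to products, with
\[
\operatorname{Exp}(x)=\frac1{1-x},\qquad \be(x)=\frac{x^{-1/2}-x^{1/2}}{\big((ux)^{-1/2}-(ux)^{1/2}\big)^g}.
\]

\begin{proof}[Proof for a $\PP^1$-bundle]
\emph{Step 1: a symmetric form of the recursion.} For $a,b\in\Z$ put
\[
F_{a,b}(s)=\fq^{-ab/2}\,\be(e^s\theta_{a,b}+e^{-s}\theta_{-a,-b})\,F^\circ(z_{a,b}e^{s/2}).
\]
We have $\be((p+p^{-1})/y)=(-1)^{1-g}/\xi(p)$. So the prefactor is the product of
\[
\big((-1)^{1-g}\fq^{1/2}\,\xi(e^sq_1^iq_2^j)\big)^{-\operatorname{sgn}(ab)}
\]
over the half-integer points $(i,j)$ of the rectangle with corners $(0,0)$ and $(a,b)$.

Suppose that $F^\circ$ is rational and symmetric, with poles only at $w\in q_1^\Z q_2^\Z$. Then $F_{-a,-b}(s)=F_{a,b}(-s)$. Each coefficient of $F^\circ$ is even or odd in $z$. Hence (Z1) and (Z2) are equivalent to
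\begin{equation}\label{eq:germ}
\text{every $F_{a,b}$ is regular at $s=0$, and $F_{a,b}(0)$ is even in $a$ and in $b$.}
\end{equation}

\emph{Step 2: the normalized product.} Write $\rho+nK=\delta f-mK/2$. Then $m=\rho\cdot f-2n$, and $\delta$ is independent of $n$. With $A=1-gu$ we have $Z_f=\operatorname{Exp}(-w(A\Omega+\overline{A\Omega}))$. Therefore
\begin{multline*}
\frac{(\sigma_1Z_f)(wq_1^m)\,(\sigma_2Z_f)(wq_2^m)}{Z_f(w)}=\operatorname{Exp}\big(-w(A\Omega_m+\overline{A\Omega_{-m}})\big)\\
=\big((-1)^{m(m-1)/2}z^{-m^2}\kappa^{-(m^3-m)/6}\big)^{1-g}u^{gm/2}\,\be(w\Omega_m+w^{-1}\Omega_{-m}).
\end{multline*}
The powers of $\bQ$ and $\kappa$ in the definition of $F*_\rho G$ equal
\[
z^{-\chi(\rho)}\,(\fq\kappa^\delta)^{m^2/4}\,z^{m\delta}\,\big(z^{m^2}\kappa^{m^3/6}\big)^{1-g},
\]
up to a factor independent of $n$ and $z$. The factor $\epsilon^n$ cancels the remaining signs and linear exponents. So, up to a factor independent of $z$, the series $B^\circ=(F*_\rho G)^\circ$ is
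\[
\sum_{m}(\fq\kappa^\delta)^{m^2/4}z^{m\delta}\,\be(w\Omega_m+w^{-1}\Omega_{-m})\,
(\sigma_1F^\circ)(zq_1^{m/2},\fq q_1^\delta)\,(\sigma_2G^\circ)(zq_2^{m/2},\fq q_2^\delta),
\]
where $m\equiv\rho\cdot f\bmod2$. It is rational in each order in $\fq$, with poles only at $w\in q_1^\Z q_2^\Z$. The substitution $m\mapsto-m$ shows that it is symmetric.

\emph{Step 3: cancellation of poles.} Let $F'_{c,b}$ be $\sigma_1F_{c,b}$ evaluated at $\fq q_1^\delta$, and let $G'_{a,c}$ be $\sigma_2G_{a,c}$ evaluated at $\fq q_2^\delta$. Put $x=e^s$ and $c=a+b+m$. By~\eqref{eq:char},
\[
B_{a,b}=\phi_a\,\psi_b\sum_c\omega_c\,F'_{c,b}\,G'_{a,c},
\]
where
\begin{align*}
\omega_c&=(\fq\kappa^\delta)^{c^2/4}\,x^{c\delta/2}\,\be(x\Omega_c+x^{-1}\Omega_{-c}),\\
\phi_a&=(\fq q_1^{-\delta}q_2^\delta)^{a^2/4}\,x^{-a\delta/2}\,\be(xq_1^a\Omega_{-a}+x^{-1}q_1^{-a}\Omega_a),
\end{align*}
and $\psi_b$ is $\phi_b$ with $q_1$ and $q_2$ exchanged.

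The character $q_1^a\Omega_{-a}$ has no constant term. So $\phi_a$ is regular at $s=0$, and $\phi_{-a}(s)=\phi_a(-s)$. The same holds for $\psi_b$. Moreover $\omega_0=1$ and $\omega_{-c}(s)=\omega_c(-s)$. For $c\ne0$ the function $\omega_c$ has a simple pole, say $\omega_c=\alpha/s+\alpha'+O(s)$.

The terms $c$ and $-c$ add up to
\[
\omega_c(s)F'_{c,b}(s)G'_{a,c}(s)+\omega_c(-s)F'_{c,-b}(-s)G'_{-a,c}(-s).
\]
By~\eqref{eq:germ} for $F$ and $G$, the poles cancel. The value at $s=0$ is that of
\[
2\alpha'F'_{c,b}G'_{a,c}+\alpha\,G'_{a,c}\,\partial_s(F'_{c,b}+F'_{c,-b})+\alpha\,F'_{c,b}\,\partial_s(G'_{a,c}+G'_{-a,c}),
\]
which is even in $a$ and in $b$. Thus $B$ satisfies~\eqref{eq:germ}.
\end{proof}

\begin{proof}[Proof in general]
We use induction, with $D\to D^+$ as before. Write $\rho=\rho^+-\mu e$, where $\mu\in\Z+\frac12$. Put $\mu_n=(\rho+nK)\cdot e=\mu-n$. Since $\sum_{p\in\Pi}p=-y\Omega$, the ratio
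\[
L_\pm=\frac{(\sigma_1Z_{\pm e})(\bQ q_1^{\rho+nK})\,(\sigma_2Z_{\pm e})(\bQ q_2^{\rho+nK})}{Z_{\pm e}}
\]
is the finite product of the $1+p\,\bQ^{\pm e}$ over the monomials $p$ of $-y\Omega_{\pm\mu_n-1/2}$. These two characters are dual. Taking the rank and determinant gives
\[
L_+=\bQ^{(\mu_n^2-1/4)e/2}\,\kappa^{\mu_n^3/6-\mu_n/24}\,L_- .
\]
Now $K=K_{D^+}+e$. So the monomials in the $n$-th terms for $D$ and for $D^+$ differ by the factor
\[
\bQ^{(\mu^2-\mu_n^2)e/2}\,\kappa^{(\mu^3-\mu_n^3)/6-n/24}.
\]
With $k_0=(\mu^2-\frac14)/2$ we obtain
\begin{equation}\label{eq:flopstar}
(F*_\rho G)^+=\kappa^{\mu k_0/3}\sum_{k,k'}\bQ^{-(k+k'-k_0)e}\,q_1^{-k\mu}q_2^{-k'\mu}\,F^{(k)}*_{\rho^+}G^{(k')} .
\end{equation}
The finiteness condition of Definition~\ref{def:V2} holds because $L_+$ is a polynomial. Since $\chi(\rho)=\chi(\rho^+)-k_0$, the other condition follows from the induction hypothesis and the closedness of the spaces for $D^+$.
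\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem~\ref{thm:II}]
Fix $D=D_i$. We must show that $\cB_\br(Z)\in V_{-\chi_i(\br)}(D,X)$. Expand both copies of $Z$ by~\eqref{eq:I}, and divide the sum over $N$ into cosets $N_0+\Z D$. By~\eqref{eq:P}, all these sums converge $H$-adically. The contribution of $\beta,\beta'$ and one coset is a scalar multiple of
\[
\bQ^{\beta+\beta'-N_0(N_0+\br)/2}\;\iota_*\big(W_{D\cdot\beta}*_\rho W_{D\cdot\beta'}\big),\qquad\rho=(N_0+\br/2)|_D .
\]
By Propositions~\ref{prop:closure} and~\ref{prop:W}(c), the second factor lies in $V_\nu(D,X)$ with $\nu=D\cdot(\beta+\beta')-\chi_i(\br+2N_0)$. Riemann--Roch gives
\begin{equation}\label{eq:RR}
\chi_i(\br+2N)-\chi_i(\br)=\tfrac12D_i\cdot N\cdot(N+\br).
\end{equation}
So the whole contribution lies in $V_{-\chi_i(\br)}(D,X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:III}]
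The spaces $V_\nu(D_i,X)$ are modules over the ring of neutral series. So $\widehat Z_X$ satisfies~\eqref{eq:I} for all $i$, and its neutral part is $1$. Let $\beta\ne0$. If $D_i\cdot\beta\ge0$ for all $i$, then either $\beta$ is neutral or $J\cdot\beta<0$. In both cases its coefficient vanishes. Otherwise~\eqref{eq:I} expresses its coefficient through those of smaller $H$-degree. This proves (a).

By~\eqref{eq:RR}, every class $\beta$ in the $N$-th term of~\eqref{eq:B} satisfies
\begin{equation}\label{eq:ineq}
J\cdot\beta\ge h(\br+2N)-h(\br)\ge-h(\br).
\end{equation}
Let $\Lambda$ be the part of $\cB_\br(\widehat Z_X)$ on the classes with $D_i\cdot\beta=\chi_i(\br)$ for all $i$. The difference $\cB_\br(\widehat Z_X)-\Lambda\widehat Z_X$ has no terms in these classes. It is supported where $J\cdot\beta\ge-h(\br)$, and by Theorem~\ref{thm:II} it lies in every $V_{-\chi_i(\br)}(D_i,X)$.

Suppose that the difference is nonzero, and let $\beta$ be a class of least $H$-degree in it. Then $D_i\cdot\beta\ge\chi_i(\br)$ for all $i$, and at least one inequality is strict. So $J\cdot\beta<-h(\br)$, a contradiction.

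Finally, the terms of $\Lambda$ have equality throughout~\eqref{eq:ineq}. They come only from fluxes with $h(\br+2N)=0$ and from terms of $\widehat Z_X$ on which $J$ vanishes. This gives the formula in (b), and also (c).
\end{proof}

\section{Examples}\label{s:ex}

\subsection{Local surfaces}
Let $S$ be a ruled surface with $-K_S$ nef, and let $X=K_S$. An admissible orientation exists by Lemma~\ref{lem:or}, and Theorem~\ref{thm:III} applies with $J=-S$. For $\br=2M-K_S$ we have
\[
h(\br+2nS)=\chi(S,M+nK_S).
\]
If $S$ is a weak del Pezzo surface and $M=0$, this equals $1+n(n-1)K_S^2/2>0$. We obtain, for the motivic invariants, the refined vanishing equation whose Nekrasov--Shatashvili limit is studied in~\cite{FGZ}.

If $S$ is a rational elliptic surface and $M\cdot K_S=0$, then $h=1+M^2/2$. So $M=0$ gives a vanishing equation, and the $240$ roots of $E_8$ give unity equations in which $\Lambda$ is a theta function. These are the E-string equations of~\cite{GHKSW}.

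Lemma~\ref{lem:flop} and equation~\eqref{eq:flopstar} apply equally to the contraction $\mathbb F_1\to\PP^2$. Let $L$ be the pullback of a line, and take $M=0,-L,-2L$. Then $h$ equals $(2n-1)^2$, $4n^2-n$ and $4n^2+2n$, respectively, and $k_0=0$. For $F=\widehat Z_X$ we have $F^{(k)}=0$ for $k<0$, and $F^{(0)}$ is the normalized series of local $\PP^2$. The terms $k=k'=0$ of~\eqref{eq:flopstar} give its three blowup equations, with $\Lambda=0,1,1$.

\subsection{Elliptic threefolds}
Let $B$ be a resolution of an affine surface singularity, and let $\varpi:X\to B$ be a flat projective genus one fibration. Suppose that the components $D_i$ over the exceptional curves are smooth and ruled. Then~\eqref{eq:P} holds. For $J$ take $-\varpi^*\Theta$, where $\Theta$ is an effective exceptional divisor that is negative on every exceptional curve. So Theorem~\ref{thm:III} applies, and in particular determines $\widehat Z_X$.

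Suppose further that each $D_i$ is ruled by components $f_i$ of the fibres of $\varpi$. Let $\br$ satisfy $\br\cdot f_i=0$, and $\br\cdot e=\pm1$ for the exceptional classes $e$ of the chosen blowdowns. Then $\chi_i(\br)=0$, and
\[
h(\br+2N)=-\tfrac12J\cdot N^2\ge0
\]
by Zariski's lemma. So $\cB_\br(\widehat Z_X)=\Lambda\widehat Z_X$. This is the geometric form of the unity elliptic blowup equations of~\cite{GHKSW}. The argument does not depend on whether the gauge algebra is classical or exceptional.

\subsection{A compact threefold}
Let $X$ be a smooth Weierstrass Calabi--Yau threefold over $\PP^1\times\PP^1$, with section $D$ and elliptic fibre class $E$. Every orientation is admissible, and~\eqref{eq:P} holds. By Theorem~\ref{thm:I}, the coefficient of $\bQ^{dE}$ in $Z_X$ is the finite sum
\[
\sum_{\gamma\ \mathrm{effective},\ -K\cdot\gamma\le d}Z_{X,dE+\gamma}\,\bQ^\gamma\,W_{d+K\cdot\gamma}.
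\]
So for each $d$, finitely many curve classes determine the refined invariants of all classes $dE+\gamma$.

Take $\br=D$, for which the shift in Theorem~\ref{thm:II} is $1$. The coefficient of $\bQ^{dE}$ in $\cB_\br(Z_X)$ then has the same form, with $d-1$ in place of $d$. It vanishes for $d=0$, and it is a scalar multiple of $W_{d-1}$ for $d=1,2$. For every $d$ we obtain infinitely many bilinear relations among the refined invariants of $X$.

\end{document}
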